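\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}

\title{Phase Transition of the Eight-vertex Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Baxter's formulas for the free energy and the interfacial tension of the zero-field eight-vertex model on the square lattice, and we establish his phase diagram for all positive weights. If every weight is less than the sum of the other three, all correlations decay exponentially. If one weight exceeds the sum of the other three, there is long-range order. The same surface is the exact threshold for the local Markov chain on the torus: from a warm start it mixes in polynomial time on one side, and can take exponential time on the other.

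The proof does not use the Bethe ansatz. We show that the \emph{inversion relation} for the transfer matrix holds in operator norm with an exponentially small error. As a consequence every eigenvalue has a \emph{degree}, a winding number that cannot change inside a phase and that controls the size of the eigenvalue. The degrees are then read off at zero temperature.
\end{abstract}

\section{Introduction}\label{sec:intro}

Orient the edges of a 4-regular graph so that every vertex has even in-degree. A vertex then sees one of eight arrow patterns, and these form four pairs under reversal of all arrows. The zero-field \emph{eight-vertex model} gives the pairs weights $a,b,c,d$. On the square lattice, $a$ is the weight of the pattern whose arrows all point right or up, and $b$ of the one whose arrows all point right or down. The two saddles have weight $c$, and the source and the sink have weight $d$. The weight of an orientation is the product of its vertex weights.

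In this paper $a,b,c,d>0$, and the graph is the torus with $N$ columns and $M$ rows, both even. We write $Z_{N,M}$ for the \emph{partition function}, the total weight of all such orientations, and $\mu_{N,M}$ for the Gibbs distribution.

The model is due to Sutherland~\cite{Sut} and Fan and Wu~\cite{FW}. Baxter's exact solution~\cite{Bax72,Bax} predicts five phases:
\begin{enumerate}[(1),itemsep=0pt]
\item two ferroelectric phases, $a>b+c+d$ and $b>a+c+d$;
\item two anti-ferroelectric phases, $c>a+b+d$ and $d>a+b+c$;
\item the disordered phase, where each weight is less than the sum of the other three.
\end{enumerate}
We call the weights \emph{ordered} in cases (1) and (2), \emph{disordered} in case (3), and \emph{critical} otherwise.

This picture has guided the study of the model in approximate counting. Cai, Liu, Lu and Yu~\cite{CLLY} proved that on general 4-regular graphs the partition function is NP-hard to approximate for all ordered weights, and gave an FPRAS for part of the disordered phase. An FPRAS is now known when each squared weight is at most the sum of the other three squares~\cite{CL20,OAI}, and in the disordered phase of the six-vertex model $d=0$~\cite{ChL}. On the square lattice, Greenberg and Randall~\cite{GR} proved that the chain that reverses one face at a time mixes torpidly for large $d$, and Cai and Liu~\cite{CL21} gave an FPTAS at low temperature.

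The physical side of this comparison has not had the same status. Baxter's algebraic identities are theorems. His computation of the largest eigenvalues of the transfer matrix, however, assumes that certain functions keep the pattern of zeros that they have at low temperature. To our knowledge, neither the free energy nor the phase diagram has been proved for general weights. We prove both.

We need some notation to state the formulas. Put
\begin{equation}\label{eq:w}
(w_0,w_1,w_2,w_3)=\tfrac12\,(a+b,\;c+d,\;c-d,\;a-b),
\end{equation}
and let $W_1\ge W_2\ge W_3\ge W_4$ be the absolute values of these numbers. The weights are critical exactly when $W_2=W_3$. Otherwise the weights
\[
(a^*,b^*,c^*,d^*)=(W_3+W_4,\;W_3-W_4,\;W_1+W_2,\;W_1-W_2)
\]
satisfy $c^*>a^*+b^*+d^*$. Write $[z]_p=\prod_{m\ge0}(1-zp^m)(1-p^{m+1}/z)$. There are $\alpha,\beta,\gamma\in[0,1)$ with
\begin{equation}\label{eq:param}
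\frac{(a^*,b^*,d^*)}{c^*}=\big(\alpha\, g(\beta)g(\gamma),\ \beta\, g(\alpha)g(\gamma),\ \gamma\, g(\alpha)g(\beta)\big),
\qquad g(\zeta)=\frac{[\zeta^2]_{q^2}}{[q\zeta^2]_{q^2}},\quad q=(\alpha\beta\gamma)^2 .
\end{equation}
This is Baxter's elliptic parametrization, extended by continuity to $q=0$ (see Section~\ref{sec:prelim}). Define
\begin{equation}\label{eq:kappa}
\kappa=c^*\exp\sum_{m\ge1}\frac{(\alpha\beta)^{2m}(1-\alpha^{2m})(1-\beta^{2m})(1-\gamma^{2m})^2}{m\,\big(1+(\alpha\beta)^{2m}\big)(1-q^{2m})}.
\end{equation}
Throughout, $\delta$ and $C$ are positive constants that depend only on the weights and may change from line to line. The same holds for the constants in $O(\cdot)$.

\begin{theorem}\label{thm:exact}
\begin{enumerate}[(1),itemsep=0pt]
\item For all noncritical weights, $Z_{n,n}=2\kappa^{n^2}\big(1+O(e^{-\delta n})\big)$. For critical weights, $\lim_n Z_{n,n}^{1/n^2}$ exists and equals the continuous extension of $\kappa$.
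\item Let $Z'_{N,M}$ be the partition function in which the $M$ horizontal edges between two adjacent columns change direction at their midpoints. For all ordered weights, with $p=(\alpha\beta)^4$,
\[
\lim_{N\to\infty}\lim_{M\to\infty}\big(Z'_{N,M}/Z_{N,M}\big)^{1/M}=\alpha\,\frac{[-\beta/\alpha]_p}{[-\alpha^3\beta]_p}.
\]
\end{enumerate}
\end{theorem}

Part (1) is Baxter's free energy. Part (2) gives the interfacial tension, and at $\alpha=\beta$ it is the product found by Baxter~\cite[Chapter 10]{Bax}.

The \emph{face-flip chain} picks a uniformly random face and reverses its four edges with the heat-bath probability. On the torus it has four communicating \emph{classes}, and its stationary distribution on a class is the conditioned Gibbs distribution. A start is \emph{$B$-warm} if its density with respect to this distribution is at most $B$. For ordered weights, fix one of the two orientations in which every vertex has the largest weight. Let $s_e=1$ if the edge $e$ agrees with it, and $s_e=-1$ otherwise.

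\begin{theorem}\label{thm:main}
The following hold on the $n\times n$ torus for all large even $n$.
\begin{enumerate}[(1),itemsep=0pt]
\item Let the weights be disordered. If $f_1,f_2$ are bounded by $1$ and depend on two squares of side at most $n/4$ at distance $r$, then $|\Cov(f_1,f_2)|\le Ce^{-\delta r}$. In every class, the face-flip chain from any $B$-warm start is within total variation distance $\varepsilon$ of stationarity after $(nB/\varepsilon)^C$ steps.
\item Let the weights be ordered. There is a constant $P>0$ such that $\E[s_es_{e'}]=P+O(e^{-\delta r})$ for vertical edges $e,e'$ at distance $r$. In the most likely class there is a $2$-warm start from which the face-flip chain stays at distance at least $1/4$ from stationarity for $e^{\delta n}$ steps.
\end{enumerate}
\end{theorem}

\begin{remark}
Thus the boundary of the NP-hard region of~\cite{CLLY} is a phase transition in the mathematical sense, and the torpid mixing found in~\cite{GR} extends on the torus exactly up to it. We do not settle whether the whole disordered phase admits an FPRAS on general graphs. We also do not treat worst-case starts or fixed boundary conditions, and we do not compute $P$.
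\end{remark}

Both theorems come from a description of the entire spectrum of the transfer matrix (Theorem~\ref{thm:spectrum}). That matrix belongs to a commuting family $T(\zeta)$, where $\zeta$ ranges over an annulus. The \emph{inversion relation} of Stroganov~\cite{Str} and Baxter~\cite{Bax82} says that $T(\zeta)$ should be nearly a multiple of a unitary matrix on the boundary of the annulus. Its error term is known to be a fused transfer matrix~\cite{KRS,Pea}. Physicists neglect this term and assume a zero-free region, which yields the free energy and, as in Kl\"umper and Zittartz~\cite{KZ}, the excitations. For the isotropic Heisenberg chain, Ilievski, Medenjak and Prosen~\cite{IMP} bounded the error in the normalized Hilbert--Schmidt norm. Such a bound concerns typical eigenvalues and not the largest ones.

Our main step, Lemma~\ref{lem:inversion}, bounds the error in operator norm. On two circles away from the unit circle it is a partial trace of a unitary operator, so its norm is at most $3$. Between these circles it has a zero of order $N$. The maximum principle therefore makes it exponentially small. In particular no eigenvalue vanishes on the unit circle, and its winding number there stays constant as we move to zero temperature. This proves the statement about zeros that the exact solution assumes.

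Earlier rigorous results cover special weights. These include the free-fermion case $a^2+b^2=c^2+d^2$~\cite{FW} and its small perturbations~\cite{Mas}, the case $a+c=b+d$~\cite{Cas}, and the supersymmetric case~\cite{HL}. For the six-vertex model the Bethe ansatz has been made rigorous~\cite{DGHMT,DKKMT}; see also~\cite{GP,FK26}, and~\cite{Liu,FR} for torpid mixing. The phase diagram of the closely related ferromagnetic Ashkin--Teller model is obtained in~\cite{ADG} by percolation methods.

\section{Preliminaries}\label{sec:prelim}

Give an edge the bit $0$ if it points right or up, and the bit $1$ otherwise. Let $\sigma^0$ be the $2\times2$ identity and $\sigma^1,\sigma^2,\sigma^3$ the Pauli matrices. The vertex weights form a matrix indexed by the bits on the (left, lower) edges and on the (right, upper) edges:
\[
R=\begin{bmatrix}a&0&0&d\\0&b&c&0\\0&c&b&0\\d&0&0&a\end{bmatrix}=\sum_{i=0}^3w_i\,\sigma^i\otimes\sigma^i .
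\]
It commutes with every $\sigma^i\otimes\sigma^i$. Subscripts will indicate the tensor factors on which a matrix acts. For $t\in\{0,1,2,3\}$, the \emph{transfer matrix with twist $t$} is the operator
\[
T_t=\tr_0\big(\sigma^t_0\,R_{0N}\cdots R_{01}\big)\quad\text{on }(\C^2)^{\otimes N}.
\]
We have $Z_{N,M}=\tr T_0^M$ and $Z'_{N,M}=\tr T_1^M$. The operators $\Pi^i=(\sigma^i)^{\otimes N}$ commute with each other and with $T_0$. Here $\Pi^1$ reverses all arrows of a row, and $\Pi^3$ measures their parity.

The following symmetries, which go back to~\cite{FW}, hold for all complex $w$.
\begin{enumerate}[(S1),itemsep=0pt]
\item Changing the sign of $w_2$ transposes $T_t$, because $\sigma^2$ is the only antisymmetric Pauli matrix.
\item For a permutation $\pi$ of $\{1,2,3\}$, choose a unitary $u$ with $u\sigma^iu^\dagger=\pm\sigma^{\pi(i)}$. Permuting $w_1,w_2,w_3$ conjugates $R$ by $u\otimes u$. Up to sign and conjugation by $u^{\otimes N}$, this permutes the $T_t$ and the $\Pi^i$ in the same way.
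\item Replacing $w$ by $(w_2,w_3,w_0,w_1)$ replaces $R$ by $(\sigma^2\otimes1)R(1\otimes\sigma^2)$. Since $\sigma^2_0R_{0l}\sigma^2_0=\sigma^2_lR_{0l}\sigma^2_l$, it replaces $T_t$ by $U_{\rm e}T_tU_{\rm o}$, where $U_{\rm e}$ and $U_{\rm o}$ are the products of $\sigma^2$ over the even and the odd sites.
\end{enumerate}
These operations generate all signed permutations of $w$. Next let $(\epsilon_0,\epsilon_1,\epsilon_2,\epsilon_3)=(1,1,1,-1)$. Then $(\sigma^i)^\top=\overline{\sigma^i}=\epsilon_i\,\sigma^1\sigma^i\sigma^1$, and expanding the trace in Pauli matrices gives
\begin{equation}\label{eq:adjoint}
T_t(a,b,c,d)^\dagger=\epsilon_t\,T_t(\bar b,\bar a,\bar c,\bar d).
\end{equation}

Now fix $x,\gamma\in(0,1)$ and put $q=(x\gamma)^2$ and $s(\zeta)=q^{1/4}g(\zeta)/\zeta$. In Jacobi's notation with nome $q$, we have $s(e^{-\pi u/2K})=-i\sqrt k\,\mathrm{sn}(iu)$. So $s$ decreases from $\infty$ to $0$ on $(\sqrt q,1]$, and
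\begin{equation}\label{eq:s}
s(1/\zeta)=-s(\zeta),\qquad s(\zeta)\,s(\sqrt q/\zeta)=1,\qquad
s(x/\zeta)\,s(x\zeta)=\frac{s(x)^2-s(\zeta)^2}{1-s(x)^2s(\zeta)^2}.
\end{equation}
The last identity is the addition theorem. Define $R(\zeta)$ and $T_t(\zeta)$ by the weights
\begin{equation}\label{eq:family}
a(\zeta)=s(x/\zeta)s(\gamma),\qquad b(\zeta)=s(\zeta)s(\gamma),\qquad c(\zeta)=1,\qquad d(\zeta)=s(\zeta)s(x/\zeta).
\end{equation}
They are holomorphic for $x\gamma<|\zeta|<1/\gamma$. At $x=\alpha\beta$ and $\zeta=\alpha$ they are the weights in~\eqref{eq:param}. We quote two algebraic facts from Baxter~\cite[Sections 9.6, 10.4 and 10.7]{Bax}.
\begin{enumerate}[(B1),itemsep=0pt]
\item All positive weights with $c=1>a+b+d$ have the form~\eqref{eq:family} for some $x,\gamma\in(0,1)$ and $\zeta\in(x,1)$.
\item The Yang--Baxter equation holds:
$R_{12}(\zeta/\zeta')R_{13}(\zeta)R_{23}(\zeta')=R_{23}(\zeta')R_{13}(\zeta)R_{12}(\zeta/\zeta')$.
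Hence $T_t(\zeta)$ and $T_t(\zeta')$ commute.
\end{enumerate}

The right side of~\eqref{eq:param} is continuous on $[0,1)^3$, since $q/\alpha^2=\beta^2\gamma^2$ and similarly for $\beta$ and $\gamma$. At $\gamma=0$ it gives $d^*=0$ and $(a^*\pm b^*)/c^*=(\alpha\pm\beta)/(1\pm\alpha\beta)$. By the symmetry of~\eqref{eq:param}, it therefore also covers the cases where one of $a^*,b^*,d^*$ vanishes. In the same way, $R(\zeta)$ on the unit circle is continuous in $(x,\gamma)\in[0,1)^2$. At $x=\gamma=0$ its weights are $(\zeta,0,1,0)$.

The map $\zeta\mapsto x/\zeta$ exchanges $a$ and $b$, so~\eqref{eq:adjoint} reads
\begin{equation}\label{eq:cross}
T_t(\zeta)^\dagger=\epsilon_t\,T_t(x/\bar\zeta).
\end{equation}
Thus the matrices $T_t(\zeta)$ have a common orthonormal eigenbasis, and their eigenvalues are meromorphic functions $\Lambda(\zeta)$. Moreover $T_t$ is normal for all real weights, because this is a polynomial identity that holds on an open set.

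By~\eqref{eq:s},
\begin{equation}\label{eq:unitarity}
R(\zeta)R(1/\zeta)=\rho(\zeta)\,I,\qquad
\rho(\zeta)=1-b(\zeta)^2=\frac{[x^2\zeta^2]_{q^2}\,[x^2/\zeta^2]_{q^2}\,[q]_{q^2}^2}{[x^2]_{q^2}^2\,[q\zeta^2]_{q^2}^2}.
\end{equation}
The two expressions for $\rho$ are elliptic functions with the same zeros and poles, and both equal $1$ at $\zeta=1$. We have $\rho(1/\zeta)=\rho(\zeta)$, and $\rho$ has no zero in $x<|\zeta|<1/x$. On the unit circle $b(\zeta)$ is imaginary, so $\rho\ge1$ there. Expanding the logarithms gives
\[
\log\rho(\zeta)=\sum_{m\ge1}r_m\,(2-\zeta^{2m}-\zeta^{-2m}),\qquad r_m=\frac{x^{2m}(1-\gamma^{2m})^2}{m(1-q^{2m})}.
\]
Finally define
\[
\kappa(\zeta)=\exp\sum_{m\ge1}r_m\,\frac{(1-\zeta^{2m})\big(1-(x/\zeta)^{2m}\big)}{1+x^{2m}},\qquad x^2<|\zeta|<1/x .
\]
Comparing coefficients shows that
\begin{equation}\label{eq:kappafe}
\kappa(\zeta)\kappa(1/\zeta)=\rho(\zeta),\qquad \kappa(x/\zeta)=\kappa(\zeta).
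\end{equation}
At $\zeta=\alpha$ this function is the quantity $\kappa/c^*$ of~\eqref{eq:kappa}.

\section{Spectral Properties}\label{sec:spectral}

For noncritical weights, let $j\in\{1,2,3\}$ be the index for which $w_0,w_j$ are either the two largest or the two smallest entries of $w$ in absolute value. By~\eqref{eq:w}, $j=3$ for ordered weights and $j=1$ for disordered weights.

\begin{theorem}\label{thm:spectrum}
Fix noncritical weights. For all large even $N$ and every $t$, the eigenvalues of $T_t$ can be assigned \emph{degrees} $k\in\{0,\dots,N\}$ with the following properties.
\begin{enumerate}[(1),itemsep=0pt]
\item The degrees are even if $t\in\{0,j\}$ and odd otherwise. Each $k$ of that parity occurs $2\binom Nk$ times.
\item An eigenvalue of degree $0$ has modulus $\kappa^N(1+O(e^{-\delta N}))$.
\item An eigenvalue of degree $k\ge1$ has modulus at most $\kappa^Ne^{-\delta k}$.
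\item For $i\in\{1,2,3\}\setminus\{j\}$, the operator $\Pi^i$ has both eigenvalues $\pm1$ on the span of the two eigenvectors of $T_0$ of degree $0$.
\end{enumerate}
\end{theorem}

\begin{proof}
The matrices are normal, so the statement concerns only singular values and the top eigenspace of $T_0^\dagger T_0$. It is therefore invariant under (S1)--(S3), and we may assume that the weights are those of~\eqref{eq:param} with $c^*=1$. In particular $j=3$.

Fix $r_0\in(0,1)$. We treat all $\alpha,\beta,\gamma\in(0,r_0]$ with constants that depend only on $r_0$. The cases where a parameter vanishes then follow by taking limits at fixed $N$. Put $x=\alpha\beta$.

Let $\Lambda(\zeta)$ be an eigenvalue of the family $T_t(\zeta)$, and let $F=\Lambda/\kappa^N$. This function is holomorphic on the closed annulus $\mathcal A=\{x\le|\zeta|\le1\}$. By~\eqref{eq:cross} and~\eqref{eq:kappafe},
\begin{equation}\label{eq:Fsym}
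F(x/\bar\zeta)=\epsilon_t\,\overline{F(\zeta)}.
\end{equation}
Lemma~\ref{lem:inversion} below, together with~\eqref{eq:kappafe}, has two consequences for large $N$. First, $F$ has no zero in the collar $r_0^{1/4}\le|\zeta|\le1$. Second,
\begin{equation}\label{eq:Fbdry}
\big|\log|F|\big|\le\eta:=3e^{-\delta N}
\end{equation}
on the unit circle. By~\eqref{eq:Fsym}, the same bound holds on the inner boundary of $\mathcal A$. Hence $|F|\le e^\eta$ on $\mathcal A$.

Define the degree $k$ of $\Lambda$ to be its winding number along the unit circle. This is also the winding number of $F$. Lemma~\ref{lem:degrees} gives (1) and (4). By~\eqref{eq:Fsym} and the argument principle, $F$ has exactly $2k$ zeros in $\mathcal A$.

If $k=0$, then $\log|F|$ is harmonic on $\mathcal A$. So~\eqref{eq:Fbdry} holds at $\zeta=\alpha$, which proves (2).

If $k\ge1$, the function $h=\eta-\log|F|$ is nonnegative and harmonic on the collar. Its mean over the circle of radius $r$ equals its mean over the unit circle plus $k\log(1/r)$. Take $r=r_0^{1/8}$. Harnack's inequality gives $h\ge\delta' k$ on the whole circle of radius $r$, where $\delta'>0$ depends only on $r_0$. Thus $|F|\le e^{\eta-\delta' k}$ on that circle, and by~\eqref{eq:Fsym} also on the circle of radius $x/r$. Since $x/r\le\alpha\le r$, the maximum principle gives (3).
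\end{proof}

\begin{notation}
With the \emph{error term}
\[
Y(\zeta)=\rho(\zeta)^{-N}\,T_t(1/\bar\zeta)^\dagger\,T_t(\zeta)-I=\epsilon_t\,\rho(\zeta)^{-N}\,T_t(x\zeta)\,T_t(\zeta)-I ,
\]
the inversion relation is the assertion that $Y$ is small. The second expression shows that $Y$ is holomorphic for $r<|\zeta|<1/r$, where $r=\max(x,\gamma)$. The first shows that $Y(1/\bar\zeta)=Y(\zeta)^\dagger$.
\end{notation}

\begin{lemma}\label{lem:inversion}
For every $r_0\in(0,1)$ there is $\delta>0$ such that the operator norm of the error term satisfies $\|Y(\zeta)\|\le3e^{-\delta N}$ whenever $x,\gamma\in(0,r_0]$, $N$ is even, and $r_0^{1/4}\le|\zeta|\le1$.
\end{lemma}

\begin{proof}
Take two auxiliary copies of $\C^2$, labeled $A$ and $B$, and put $L_l=R_{Al}(x\zeta)R_{Bl}(\zeta)$ for each site $l$. Then
\[
T_t(x\zeta)T_t(\zeta)=\tr_{AB}\big(\sigma^t_A\sigma^t_B\,L_N\cdots L_1\big).
\]
Let $\omega=|01\rangle+|10\rangle$ in the space $AB$, and let $V=\omega^\perp$. We have $\omega^\top\sigma^i_A=\epsilon_i\,\omega^\top\sigma^i_B$. Hence $\omega^\top R_{Al}(x\zeta)=\omega^\top R_{Bl}(1/\zeta)$, and~\eqref{eq:unitarity} gives $\omega^\top L_l=\rho(\zeta)\,\omega^\top$. So $L_l$ preserves $V\otimes\C^2$. Splitting the trace into its parts on $\omega$ and on $V$, we get
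\begin{equation}\label{eq:fusion}
Y(\zeta)=\epsilon_t\,\rho(\zeta)^{-N}\tr_V\big(\sigma^t_A\sigma^t_B\,L_N\cdots L_1\big).
\end{equation}

\medskip\noindent\textbf{A zero of order $N$.}
Let $S$ be the swap of two tensor factors. By~\eqref{eq:family}, $R(1)=S$ and $R(x)=\omega\omega^\top$. At $\zeta=1$ we therefore have $L_l=R_{Al}(x)S_{Bl}=S_{Bl}R_{AB}(x)$, which vanishes on $V\otimes\C^2$. By~\eqref{eq:fusion}, $Y$ has a zero of order at least $N$ at $\zeta=1$.

\medskip\noindent\textbf{A uniform bound when $\gamma<x$.}
Let $G=R_{AB}(1/x)\,S_{AB}$. The weights at $1/x$ are $a=s(x^2)/s(x)$, $b=-1$, $c=1$ and $d=-s(x)s(x^2)$. Since $x>q^{1/4}$ and $s(q^{1/4})=1$, we have $s(x^2)>0$ and $0<s(x)<1$. So $a>|d|$, and $G$ is positive semidefinite with kernel spanned by $\omega$.

Suppose that $|\zeta|^2=1/x$, so that $\bar\zeta=1/(x\zeta)$. Then $L_l^\dagger=R_{Bl}(1/(x\zeta))\,R_{Al}(1/\zeta)$. By (B2),
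\[
GL_l^\dagger=R_{AB}(1/x)\,R_{Al}(1/(x\zeta))\,R_{Bl}(1/\zeta)\,S_{AB}=R_{Bl}(1/\zeta)\,R_{Al}(1/(x\zeta))\,G .
\]
Multiplying by $L_l$ and using~\eqref{eq:unitarity} twice gives
\[
L_l\,G\,L_l^\dagger=\rho(\zeta)\rho(x\zeta)\,G=|\rho(\zeta)|^2\,G .
\]
Hence $\rho(\zeta)^{-1}G^{-1/2}L_lG^{1/2}$ is unitary on $V\otimes\C^2$. The twist $\sigma^t_A\sigma^t_B$ is unitary and commutes with $G$. So~\eqref{eq:fusion} is the partial trace of a unitary operator over a space of dimension $3$, and $\|Y(\zeta)\|\le3$.

The identity $Y(1/\bar\zeta)=Y(\zeta)^\dagger$ gives the same bound for $|\zeta|^2=x$. By the maximum principle,
\begin{equation}\label{eq:three}
\|Y(\zeta)\|\le3\qquad\text{for } r_0^{1/2}\le|\zeta|\le r_0^{-1/2}.
\end{equation}

\medskip\noindent\textbf{The case $\gamma\ge x$.}
Mark with a tilde the family in which $x$ and $\gamma$ are exchanged. It has the same $q$. By~\eqref{eq:s}, its weights at $1/\zeta$ are $(c,-d,a,-b)/a$, evaluated at $\zeta$. Up to the factor $1/a$, this is the operation (S3). Consequently
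\[
\widetilde T_t(1/\zeta)=a(\zeta)^{-N}U_{\rm e}\,T_t(\zeta)\,U_{\rm o},\qquad
\widetilde\rho(1/\zeta)=\frac{\rho(\zeta)}{a(\zeta)a(1/\zeta)} .
\]
The first expression for the error term now gives $\widetilde Y(1/\zeta)=U_{\rm o}Y(\zeta)U_{\rm o}$. So~\eqref{eq:three} holds for $\gamma>x$, and by continuity for $\gamma=x$.

\medskip\noindent\textbf{Conclusion.}
Let $\mathcal G$ be the Green function of the annulus in~\eqref{eq:three} with pole at $1$. For unit vectors $u,v$, the function $\log|\langle u,Yv\rangle|+N\mathcal G$ is subharmonic, because of the zero of order $N$. It is at most $\log3$ on the boundary. Hence $\|Y\|\le3e^{-N\mathcal G}$. Finally, $\mathcal G$ has a positive minimum on the compact set $r_0^{1/4}\le|\zeta|\le1$.
\end{proof}

\begin{lemma}\label{lem:degrees}
Let $x,\gamma\in(0,r_0]$, and let $N$ be even and large in terms of $r_0$. The degrees of the eigenvalues of $T_t(\zeta)$ are even for $t\in\{0,3\}$ and odd for $t\in\{1,2\}$. Each $k\in\{0,\dots,N\}$ of that parity occurs $2\binom Nk$ times. For $t=0$, each of $\Pi^1,\Pi^2$ has both eigenvalues on the span of the eigenvectors of degree $0$. For $t=1$, exactly one eigenvalue has degree $1$ and satisfies $\Lambda(1)=1$.
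\end{lemma}

\begin{proof}
Consider the matrices $T_t(\zeta)$ with $|\zeta|=1$. By continuity they form a commuting normal family for every $(x,\gamma)$ in the closed square $[0,r_0]^2$. By Lemma~\ref{lem:inversion} and $\rho\ge1$, all their eigenvalues have modulus at least $1/2$. So degrees are defined on the whole square.

Take a convergent sequence of points of the square, and choose a common orthonormal eigenbasis at each point. For $t=0$, let the basis also diagonalize the $\Pi^i$. Along a subsequence the bases converge, and then the eigenvalue functions converge uniformly on the circle. So the degrees are eventually equal to those of the limit. The same holds for the eigenvalues of the $\Pi^i$. It also holds for the numbers $\Lambda(1)$, since $T_t(1)$ is a twisted cyclic shift that does not depend on $(x,\gamma)$. The multiset of these labels is therefore locally constant, and so constant on the square.

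At $x=\gamma=0$ the weights are $(\zeta,0,1,0)$. Hence $T_t(\zeta)=T_t(1)\,\zeta^{D}$, where $D$ is a diagonal matrix that commutes with $T_t(1)$, and the degrees are the entries of $D$. For $t\in\{0,3\}$, $D$ counts the cyclically adjacent pairs of equal bits. For $t\in\{1,2\}$, the pair at the twist is counted when its bits differ instead. A string is determined by its first bit and by the set of counted pairs. This gives the stated multiplicities.

For $t=0$, the two strings with $D=0$ are the alternating ones, and $\Pi^1,\Pi^2$ exchange them up to sign. For $t=1$, the matrix $T_1(1)$ permutes the $2N$ strings with $D=1$ in a single cycle. So it has the eigenvalue $1$ exactly once on their span.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
(1) The matrix $T_0$ is real. By Theorem~\ref{thm:spectrum}(4), its two eigenvectors of degree $0$ are separated by one of the real matrices $\Pi^1,\Pi^3$. Hence their eigenvalues are real. Since $n$ is even, they contribute $2\kappa^{n^2}(1+O(ne^{-\delta n}))$ to $\tr T_0^n$. The other eigenvalues contribute at most $2\kappa^{n^2}\big((1+e^{-\delta n})^n-1\big)$. This proves the first claim. The functions $n^{-2}\log Z_{n,n}$ are uniformly Lipschitz in the logarithms of the weights, and noncritical weights are dense. This proves the second.

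(2) The matrices $T_0^2$ and $T_1^2$ are block diagonal with positive blocks, so the inner limit is $\|T_1\|/\|T_0\|$. Ordered weights are carried to the weights~\eqref{eq:param} by sign changes of $w$ and possibly the permutation $(0\,1)(2\,3)$. These are conjugates of (S1) and (S3), so they leave the twist unchanged. We may thus use the notation of the proof of Theorem~\ref{thm:spectrum}, with $t=1$ and $\alpha,\beta,\gamma>0$.

Let $\Phi(\zeta)=\zeta\,[-x/\zeta^2]_p/[-x\zeta^2]_p$ with $p=x^4$. This function is holomorphic on $\mathcal A$ and has modulus $1$ on the unit circle. It satisfies $\Phi(x/\zeta)=\Phi(\zeta)$, and its only zeros in $\mathcal A$ are $\pm i\sqrt x$. As a function of $z=\zeta^2$, $-\log|\Phi|$ is therefore the Green function of the annulus $x^2<|z|<1$ with pole $-x$. By reflection in diameters, its minimum over a circle $|z|=\alpha^2$ is attained at the point $z=\alpha^2$ opposite to the pole. We must show that $\max_F|F(\alpha)|\to\Phi(\alpha)$.

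A row with twist $1$ has an odd number of vertices of weight $a$ or $b$, so $F(-\zeta)=-F(\zeta)$. Hence $F$ has $k$ zeros in the variable $z$, and $k$ is odd. By~\eqref{eq:Fsym} these zeros are symmetric under $z\mapsto x^2/\bar z$. So one of them lies on the circle $|z|=x$. Dividing $F$ by the corresponding rotation of $\Phi$ and applying the maximum principle gives $|F(\alpha)|\le e^\eta\Phi(\alpha)$.

Now take the unique eigenvalue with $k=1$ and $\Lambda(1)=1$. The function $\overline{\Lambda(\bar\zeta)}$ is an eigenvalue with the same two properties, so $F$ is real on the real axis. Its only zero in the variable $z$ is then $x$ or $-x$, and it is simple. We have $F(1)=F(x)=1$ by~\eqref{eq:Fsym}, which rules out a single sign change on the interval $[x,1]$. So the zero is $-x$. Then $F/\Phi$ has no zeros in $\mathcal A$, and $|F(\alpha)|\ge e^{-\eta}\Phi(\alpha)$.
\end{proof}

\section{Disorder}\label{sec:disorder}

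Call the $n$ vertical edges between two adjacent rows a \emph{layer}, and let $y_i\in\{0,1\}^n$ be the bits on layer $i$. All layers have the same parity $v$. Likewise, the horizontal edges between two adjacent columns have a parity $h$ that does not depend on the columns. Two orientations differ by face flips exactly when they have the same pair $(h,v)$. These pairs label the four classes.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Fix a class and let $\mu$ be its stationary distribution. In each row, mark the horizontal edge at which the trace in $T_t$ is taken. Draw an extra uniform bit $z_0$. Let $z_{i+1}$ be $z_i$ plus the bit on the marked edge between layers $i$ and $i+1$, modulo $2$, and put $X_i=(y_i,z_i)$. Then $X_n=\tau^hX_0$, where $\tau$ flips the bit $z$.

The $n$ faces along layer $i$ act simply transitively on the $2^n$ values of $X_i$, and they change no other $X_{i'}$. So $(X_0,\dots,X_{n-1})$ is an unconstrained spin configuration on the faces, and the face-flip chain is its single-site heat-bath dynamics.

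The pair $X_i,X_{i+1}$ determines the row between them. Let $K(X_i,X_{i+1})>0$ be the weight of that row. The Fourier transform in $z$ turns $K$ into $T_0\oplus T_3$, restricted to strings of parity $v$. Here $j=1$. By Theorem~\ref{thm:spectrum}, this restriction has exactly one eigenvalue of degree $0$.

Normalize $K$ to have spectral radius $1$, and let $\varphi=\tau\varphi$ be its positive unit eigenvector. Since $K$ is normal, in the operator norm and the trace norm respectively we have
\begin{equation}\label{eq:K}
\|K^r-\varphi\varphi^\top\|\le e^{-\delta r}\quad(r\ge1),\qquad
\|K^r-\varphi\varphi^\top\|_1\le4ne^{-\delta r}\quad(ne^{-\delta r}\le1).
\end{equation}

\medskip\noindent\textbf{Correlations.}
Let $|f|\le1$, and suppose that $f$ is determined by $\ell+1\le n/2+3$ consecutive $X_i$. Insert $f$ into the product $K^\ell$ to get a matrix $K_f$. Its entries are bounded in modulus by those of $K^\ell$, so $\|K_f\|\le1$. By~\eqref{eq:K},
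\[
\E_\mu f=\frac{\tr(K_fK^{n-\ell}\tau^h)}{\tr(K^n\tau^h)}=\langle\varphi,K_f\varphi\rangle+O(e^{-\delta n}).
\]
So up to an error $O(e^{-\delta n})$, the expectation of a function of a square of side at most $n/4$ does not depend on $h$. Reflection in the diagonal preserves the four weights, so it does not depend on $v$ either.

By the same reflection we may assume that the two squares are separated vertically. One of the two gaps between them has at least $n/4-O(1)$ rows, and the other has $r'\ge r-O(1)$ rows. We may assume that $r$ is large. Then~\eqref{eq:K} gives
\[
\E_\mu f_1f_2=\langle\varphi,K_{f_1}K^{r'}K_{f_2}\varphi\rangle+O(e^{-\delta n})=\E_\mu f_1\,\E_\mu f_2+O(e^{-\delta r}).
\]
Averaging over the four classes proves the bound on the covariance.

\medskip\noindent\textbf{Mixing.}
Let $\mathcal E$ be the Dirichlet form of the chain, and let $u_0$ be the initial density divided by $B$. Its iterates $u_l$ under the chain take values in $[0,1]$. The chain is positive semidefinite, so $\Var u_{l+1}\le\Var u_l-\mathcal E(u_l)$. Apply Lemma~\ref{lem:poincare} with $\theta=(\varepsilon/B)^2$. It gives
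\[
\Var u_l\le\theta+\big(1-(\theta/n)^C\big)^l .
\]
The total variation distance after $l$ steps is at most $\frac B2\sqrt{\Var u_l}$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:poincare}
For $0<\theta\le1$ and every function $f$ with values in $[0,1]$,
\[
\Var_\mu f\le(n/\theta)^C\,\mathcal E(f)+\theta .
\]
\end{lemma}

\begin{proof}
We use the standard cut-width bound~\cite{BKMP}. Fix the spins outside a band of at most $\ell$ layers, and join two configurations of the band by correcting the faces column by column. At each step, the current configuration and its complementary mixture determine the two endpoints. The product of their weights differs from that of the endpoints only at $O(\ell)$ vertices. So the dynamics in the band has relaxation time at most $n^Ce^{C\ell}$.

Take $m=\lceil C_0\log(n/\theta)\rceil$ with $C_0$ large. If $m>n/2$, the cut-width bound for the whole torus proves the lemma. Otherwise choose an even number of layers around the torus, with gaps between $m$ and $2m$, and call their states $X^{(1)},X^{(2)},\dots$.

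Let $\pi=\varphi^2$, and write $K^r(X,X')=\varphi(X)\varphi(X')(1+e_r(X,X'))$. The norm of $e_r$ in $L^2(\pi\otimes\pi)$ is the Hilbert--Schmidt norm of $K^r-\varphi\varphi^\top$. By~\eqref{eq:K}, it is at most $\xi:=4ne^{-\delta m}$ for $r\ge m$. With respect to the product of copies of $\pi$, the chosen states have density proportional to $\prod_l(1+e^{(l)})$. Here $e^{(l)}$ depends on $X^{(l)}$ and $X^{(l+1)}$ and has norm at most $\xi$.

Under the product measure the $e^{(l)}$ with even $l$ are independent, and so are those with odd $l$. By Cauchy--Schwarz, $\E\prod_{l\in J}|e^{(l)}|\le\xi^{|J|}$ for every set $J$. Hence the law of the chosen states is within total variation distance $O(n\xi)$ of the product measure.

Let $f_{\rm e}$ and $f_{\rm o}$ be the conditional expectations of $f$ given the chosen states of even and of odd index. They are independent under the product measure, so $\Var_\mu f_{\rm e}\le\E_\mu(f_{\rm e}-f_{\rm o})^2+O(n\xi)$. Therefore
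\[
\Var_\mu f=\E_\mu(f-f_{\rm e})^2+\Var_\mu f_{\rm e}\le3\,\E_\mu(f-f_{\rm e})^2+2\,\E_\mu(f-f_{\rm o})^2+O(n\xi).
\]
Given either set of states, the rest of the torus splits into independent bands of fewer than $4m$ layers. By the cut-width bound and tensorization of variance, both expectations are at most $n^Ce^{Cm}\mathcal E(f)$. For large $C_0$ the last term is at most $\theta$.
\end{proof}

\section{Order}\label{sec:order}

Add the bits of the fixed heaviest orientation to every configuration, modulo $2$. This permutes the four weights in the same way at every vertex, and it commutes with face flips. So we may assume that $a>b+c+d$ and that $s_e$ is $-1$ raised to the bit on $e$.

We use the following cluster expansion, in the manner of Edwards and Sokal~\cite{ES}. It is a counterpart of the decomposition into pairings in~\cite{CLLY}. The vertex weight is the sum of four nonnegative terms:
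\begin{itemize}[itemsep=0pt]
\item $a-b-c-d$ times the indicator that all four bits are equal;
\item for each of $b,c,d$, that weight times the indicator that the bits are equal within both pairs of the corresponding pairing of the four edges.
\end{itemize}
Choosing one term at each vertex partitions the edges into \emph{clusters}. Given the partition, the clusters have independent uniform signs. In particular,
\begin{equation}\label{eq:cluster}
\E[s_es_{e'}]=\Pr[\text{$e$ and $e'$ lie in the same cluster}]\ge0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
We work on tori with $N/2\le M\le2N$. Let $T=T_0/\|T_0\|$. Here $j=3$. By Theorem~\ref{thm:spectrum}, the eigenvectors of degree $0$ are real unit vectors $\psi_\pm$ with $\Pi^1\psi_\pm=\pm\psi_\pm$. Since $T$ is nonnegative, $\psi_+$ has eigenvalue $1$. The eigenvalue $\lambda$ of $\psi_-$ is real, with $|\lambda|=1-O(e^{-\delta N})$. Both vectors are fixed up to sign by the cyclic shift.

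Let $A$ and $A'$ have norm at most $1$ and anticommute with $\Pi^1$. Write $A_{+-}=\langle\psi_+,A\psi_-\rangle$ and so on; the entries $A_{++}$ and $A_{--}$ vanish. Suppose that $r\le r'$ and $r+r'\in\{M-2,M\}$. Expand $T^r$ in operator norm and $T^{r'}$ in trace norm by Theorem~\ref{thm:spectrum}. This gives
\begin{equation}\label{eq:two}
\frac{\tr(AT^rA'T^{r'})}{\tr T^M}=\frac{(\operatorname{sgn}\lambda)^r}2\big(A_{+-}A'_{-+}+A_{-+}A'_{+-}\big)+O(e^{-\delta r}).
\end{equation}

\medskip\noindent\textbf{A bottleneck.}
Choose $\chi:\{0,1\}^N\to\{\pm1\}$ that changes sign under reversal and satisfies $\chi\psi_-=|\psi_-|$. The unit vector $|\psi_-|$ is orthogonal to $\psi_-$. Since $T$ is nonnegative, $\|T|\psi_-|\|\ge|\lambda|$. The spectral gap then forces $\langle\psi_+,|\psi_-|\rangle^2=1-O(e^{-\delta N})$. Let $m$ be the largest even integer that is at most $M/2$. Applying~\eqref{eq:two} to the diagonal matrices $A=A'=\chi$ gives
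\begin{equation}\label{eq:chi}
\Pr[\chi(y_0)\ne\chi(y_m)]=O(e^{-\delta N}).
\end{equation}

Take $N=M=n$. The most likely class has probability at least $1/4$, so~\eqref{eq:chi} also holds conditionally on it. The class is invariant under reversal of all arrows, so the event $\chi(y_0)=1$ has conditional probability $1/2$.

A face flip changes only one layer. If it changes $\chi(y_0)$, then $\chi(y_0)\ne\chi(y_m)$ either before or after the flip. In stationarity, a step therefore changes $\chi(y_0)$ with probability $O(e^{-\delta n})$. Start from the stationary distribution conditioned on $\chi(y_0)=1$, which is $2$-warm. The chain leaves this event within $l$ steps with probability $O(le^{-\delta n})$. This proves the claim about the chain.

\medskip\noindent\textbf{Convergence of the two-point function.}
Let $e,e'$ be vertical edges at vertical distance $r$. Apply~\eqref{eq:two} with $A$ and $A'$ equal to $\sigma^3$ on the two sites. By~\eqref{eq:cluster} we may take absolute values, and we obtain
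\begin{equation}\label{eq:rows}
\E[s_es_{e'}]=P_N+O(e^{-\delta r}),\qquad P_N=\langle\psi_+,\sigma^3_1\psi_-\rangle^2 .
\end{equation}

Now suppose instead that the edges are at horizontal distance $r\ge1$, and use the transfer matrix of a column, which has $M$ sites. Inserting $s_e$ replaces one factor $T$ by a translate of $A=T_3/\|T_0\|$. This matrix anticommutes with $\Pi^1$. Its entries are bounded in modulus by those of $T$, so its norm is at most $1$. By~\eqref{eq:two} with rows and columns exchanged,
\begin{equation}\label{eq:cols}
\E[s_es_{e'}]=P'_M+O(e^{-\delta r}),\qquad P'_M=|A_{+-}A_{-+}| .
\end{equation}

The number $P_N$ depends only on $N$, and $P'_M$ only on $M$. Taking $e,e'$ antipodal gives $P_N=P'_M+O(e^{-\delta N})$. Comparing the tori $N\times N$ and $(N+2)\times N$ shows that $P_{N+2}-P_N=O(e^{-\delta N})$. So $P_N$ and $P'_N$ both equal $P+O(e^{-\delta N})$ for some constant $P\ge0$. With~\eqref{eq:rows} and~\eqref{eq:cols}, this is the required formula.

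\medskip\noindent\textbf{Positivity of $P$.}
Take $N=M=n$. Suppose that no cluster meets both layer $0$ and layer $m$. Then reversing all clusters that meet layer $0$ changes $\chi(y_0)$ and preserves $\chi(y_m)$. So given such a partition, the two signs differ with probability $1/2$. By~\eqref{eq:chi}, some cluster meets both layers with probability $1-o(1)$. A union bound over the $n^2$ pairs of edges, with~\eqref{eq:cluster}, gives
\[
1-o(1)\le n^2\big(P+O(e^{-\delta n})\big).
\]
This is impossible for large $n$ if $P=0$.
\end{proof}

\end{document}
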